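\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,enumerate}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[unicode,breaklinks=true,colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\lN}{\ell^2_N}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
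\allowdisplaybreaks[2]

\begin{document}
\title[Sharp Stokes resolvent estimates in $C^1$ domains]
{The sharp dependence on the angle in Stokes resolvent estimates in bounded $C^1$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liang recently proved an $L^q(\ell^2)$ estimate for the Dirichlet Stokes resolvent in a bounded $C^1$ domain of $\R^d$, for spectral parameters that stay at an angle $\theta$ from the negative axis. We show that the constant is $O(\theta^{-1-\sigma(q)-\eps})$ for every $\eps>0$, with an explicit exponent. For $d=2,3,4$,
\[
\sigma(q)=\max\big\{d\,|\tfrac12-\tfrac1q|-\tfrac12,\ \tfrac23(d-1)|\tfrac12-\tfrac1q|\big\},
\]
and this is optimal for every $1<q<\infty$. For $d\geq5$ our exponent is optimal when $q\geq4$ or $q\leq4/3$. Bounds for the Bochner--Riesz means of the Stokes operator follow. The upper bound rests on a bilinear virial inequality for the Helmholtz equation.
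\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Throughout, $\Omega\subset\R^d$, $d\geq2$, is a bounded connected open set with $C^1$ boundary, and $1<q<\infty$. For $0<\theta<\pi/2$ let $\Sigma_\theta=\{z\neq0:|\arg z|<\pi-\theta\}$. Given $\lambda_j\in\Sigma_\theta$ and $F_j\in L^q(\Omega;\C^d)$, $1\leq j\leq N$, let $u_j\in W^{1,q}_0(\Omega;\C^d)$ and $p_j\in L^q(\Omega)/\C$ solve
\begin{equation}\label{eq:S}
 \left\{\begin{aligned}
 -\Delta u_j+\nabla p_j+\lambda_j u_j&=F_j&&\text{in }\Omega,\\
 \div u_j&=0&&\text{in }\Omega,\\
 u_j&=0&&\text{on }\partial\Omega.
 \end{aligned}\right.
\end{equation}
With $\rho_j=(1+|\lambda_j|)^{1/2}$, denote by $C_q(\theta,\Omega)$ the least constant such that
\begin{equation}\label{eq:main}
 \|(\rho_j\nabla u_j)_j\|_{L^q(\Omega;\lN)}
 +\|(\rho_j^2u_j)_j\|_{L^q(\Omega;\lN)}
 \leq C_q(\theta,\Omega)\,\|(F_j)_j\|_{L^q(\Omega;\lN)}
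\end{equation}
for all $N$, $\lambda_j$ and $F_j$. The main theorem of Liang \cite[Theorem 1.1]{Liang} says that $C_q(\theta,\Omega)$ is finite, which gives maximal regularity for the Stokes operator. We study how fast this constant grows as the sector closes on the spectrum.

For a fixed angle, the theory in smooth domains goes back to Giga \cite{Giga} and Farwig and Sohr \cite{FS}; Noll and Saal \cite{NS} added the $H^\infty$-calculus. Lipschitz domains were treated, in restricted ranges of $q$, by Shen \cite{Shen12,Shen26} and by Kunstmann and Weis \cite{KW}. Breit and Gaudin \cite{BG} covered all $q$ in a class of domains that includes $C^{1,\alpha}$ domains. In $C^1$ domains, the case $N=1$ of \eqref{eq:main} is due to Geng and Shen \cite{GS}, who also proved an $L^\infty$ estimate \cite{GS2}. The proofs in \cite{GS,Liang} use boundary charts whose slope is below a threshold depending on $\theta$. The size of such charts can shrink arbitrarily fast with the threshold, so these proofs give no rate in $\theta$.

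More is known for the Laplacian. In $\R^d$ the rate is tied to the Bochner--Riesz problem; see Kwon and Lee \cite{KL}. In general domains, Gaussian bounds give a polynomial rate \cite{DOS}, and there is a H\"ormander calculus for the Stokes operator with Hodge boundary conditions \cite{Kun}. Sharp rates come from spectral cluster estimates. For \emph{smooth} boundaries, Smith and Sogge \cite{SS07} proved the sharp cluster estimates when $q\geq q_d$, where
\[
 q_2=8,\qquad q_3=5,\qquad q_d=4\quad(d\geq4).
\]
Their parametrix needs a smooth boundary. Moreover, the no-slip Stokes operator has neither Gaussian bounds nor finite speed of propagation. Nevertheless, we reach the same range for \eqref{eq:S} in $C^1$ domains. Put
\[
 \kappa=\Big|\frac12-\frac1q\Big|,\qquad
 \sigma(q)=\begin{cases}
 \max\{d\kappa-\frac12,\ \frac23(d-1)\kappa\},&2\leq d\leq4,\\[2pt]
 \max\{d\kappa-\frac12,\ (d-2)\kappa\},&d\geq5.
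 \end{cases}
\]
The maximum equals $d\kappa-\frac12$ exactly when $\max\{q,q'\}\geq q_d$.

\begin{thm}\label{thm:upper}
Let $\Omega$ be a bounded connected $C^1$ domain in $\R^d$, $d\geq2$. For $1<q<\infty$ and $\eps>0$ there is $C=C(d,q,\eps,\Omega)$ such that
\[
 C_q(\theta,\Omega)\leq C\,\theta^{-1-\sigma(q)-\eps},\qquad 0<\theta<\pi/2.
\]
\end{thm}

\begin{thm}\label{thm:lower}
Let $d\geq2$. The following bounds hold for all $1<q<\infty$ and $0<\theta<\pi/2$.
\begin{enumerate}[\upshape(a)]
\item For every $\Omega$ we have $C_q(\theta,\Omega)\geq c_q\,\theta^{-\frac12-d\kappa}$.
\item There is a bounded connected $C^1$ domain $\Omega_*\subset\R^d$, independent of $q$, such that $C_q(\theta,\Omega_*)\geq c_{q,\eps}\,\theta^{-1-\frac23(d-1)\kappa+\eps}$ for every $\eps>0$.
\end{enumerate}
Both bounds hold already for $N=1$ and without the gradient term.
\end{thm}

Thus $C_q(\theta,\Omega)=\theta^{-\frac12-d\kappa+o(1)}$ in \emph{every} bounded $C^1$ domain when $\max\{q,q'\}\geq q_d$. For $d\leq4$ we have $C_q(\theta,\Omega_*)=\theta^{-1-\sigma(q)+o(1)}$ for \emph{all} $q$. In these dimensions neither the exponent $\sigma(q)$ nor the threshold $q_d$ can be lowered.

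Let $A$ be the self-adjoint Stokes operator on $L^2_\sigma(\Omega)$, and let $P$ be the Helmholtz projection.

\begin{cor}\label{cor:BR}
If $\alpha>\sigma(q)$, then for all $N$, all $R_j>0$ and all $F_j\in L^2\cap L^q$,
\[
 \big\|\big((1-A/R_j)_+^\alpha PF_j\big)_j\big\|_{L^q(\Omega;\lN)}
 \leq C(d,q,\alpha,\Omega)\,\|(F_j)_j\|_{L^q(\Omega;\lN)}.
\]
\end{cor}

For $\max\{q,q'\}\geq q_d$ the condition on $\alpha$ is the classical Euclidean one. To prove the corollary, apply Cauchy's formula on each eigenspace to get
\[
 (1-A/R)_+^\alpha=\frac1{2\pi}\int_{-\pi}^{\pi}(1-e^{it})^\alpha\,Re^{it}(Re^{it}-A)^{-1}\,dt .
\]
By Theorem \ref{thm:upper}, the integrands with $R=R_j$ define an operator of norm $O(|t|^{\alpha-1-\sigma(q)-\eps})$ on $L^q(\lN)$. This is integrable for small $\eps$.

\begin{rem}
We leave two questions open. We do not know when $\eps$ can be removed from Theorem \ref{thm:upper}. Also, for $d\geq5$ and $0<\kappa<1/4$ our upper and lower exponents differ.
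\end{rem}

To describe the proof, rescale so that $|\lambda|=1$, and put $T=1/\theta$. Waves then travel a distance $T$ before they are damped. We first localize the $L^2$ estimate to balls of radius $T$. For this we combine a Rellich identity, as in \cite{Shen12}, with a variant of the pressure estimate of Geng and Shen \cite{GS2}. The same argument bounds the stress on the boundary.

The main step is a local $L^2$--$L^q$ estimate which uses this bound in place of a parametrix. It comes from a stationary analogue of the bilinear virial identities of Planchon and Vega \cite{PlV}, related to Serre's work on divergence-free positive tensors \cite{Serre}. The passage from the local estimate to \eqref{eq:main} follows the argument of Fefferman and Stein \cite{Fef} in the weighted form of Christ \cite{Christ}. Liang's theorem is used for positive $\lambda_j$ only.

For Theorem \ref{thm:lower}(b) we guide a wave along a shallow curved groove and then spread it with a mirror. The guided wave is a whispering gallery mode, as in Grieser's work \cite{Grieser}. It fills a tube of width about $T^{1/3}$, like the examples of Smith and Sogge \cite{SS94} for Lipschitz metrics.

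Section \ref{sec:prelim} contains a reduction and the pressure estimate. The virial inequality is proved in Section \ref{sec:whole}. Theorems \ref{thm:upper} and \ref{thm:lower} are proved in Sections \ref{sec:bounded} and \ref{sec:lower}.

\section{Notation and preliminaries}\label{sec:prelim}

It suffices to treat finite $N$. Velocities and forces are extended by zero to $\R^d$, and $\|\cdot\|_q$ is the norm of $L^q(\R^d)$ or $L^q(\R^d;\lN)$. As in \cite{Liang}, we abbreviate $\|X\|+\|Y\|$ to $\|X,Y\|$ and $(\rho_j^2u_j)_j$ to $\rho^2u$. Constants in $\lesssim$ may depend on $d,q,\eps,\Omega$, but \emph{never on $\theta$}, $N$ or the $\lambda_j$. We write $\delta(x)$ for the distance from $x$ to the boundary, $aB$ for the concentric dilate of a ball $B$, and $\cM$ for the Hardy--Littlewood maximal operator. The Fourier transform is unitary.

Problem \eqref{eq:S} is uniquely solvable for all $1<q<\infty$ \cite{GS}. The map $F_j\mapsto u_j$ is symmetric for the bilinear pairing $\int F\cdot G$. The projection $P$ is bounded on $L^q(\Omega)$ \cite{FMM}, hence on $L^q(\Omega;\lN)$. Replacing $F_j$ by $PF_j$ does not change $u_j$.

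\subsection{Reduction to local averages}

\begin{lem}[Local averages]\label{lem:reduce}
Let $u_j^\sharp(x)$ be the mean of $|u_j|$ over $B(x,1/\rho_j)$. Then
\[
 \|\rho\nabla u\|_q\lesssim\|F,\rho^2u\|_q\lesssim\|F,\rho^2u^\sharp\|_q .
\]
\end{lem}

\begin{proof}
The field $u_j$ also solves \eqref{eq:S} with parameter $|\lambda_j|$ and force $F_j+(|\lambda_j|-\lambda_j)u_j$. Since $C_q(\pi/4,\Omega)<\infty$ by \cite[Theorem 1.1]{Liang}, the first inequality follows. For $0<s<1$ we have
\[
 |u_j|\leq s^{-d}u_j^\sharp+C_d\,s\rho_j^{-1}\cM(\nabla u_j)\quad\text{a.e.}
\]
The vector-valued maximal inequality \cite{FeSt} and the first inequality give
\[
 \|\rho^2u\|_q\leq s^{-d}\|\rho^2u^\sharp\|_q+Cs\|F,\rho^2u\|_q .
\]
Choose $s$ small.
\end{proof}

\subsection{Boundary values and the pressure}

Let $(u,p)$ solve a single problem \eqref{eq:S} with $F\in C^\infty_{c,\sigma}(\Omega)$. Then $p$ is harmonic in $\Omega$, and $F-\lambda u$ is bounded. Subtract a volume potential and apply the $L^2$ regularity theorem for the Stokes system \cite{FKV,MW}. It shows that $\nabla u$ and $p$ have nontangential maximal functions in $L^2(\partial\Omega)$ and nontangential limits a.e. On $\partial\Omega$ we have $\nabla u=\partial_nu\otimes n$ and $n\cdot\partial_nu=0$.

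We may therefore integrate by parts. For any constant $c$, put $\widetilde p=(p-c)1_\Omega$ and $\tau=\partial_nu-(p-c)n$. Then
\begin{equation}\label{eq:extended}
 -\Delta u+\nabla\widetilde p+\lambda u=F+\tau\,dS\qquad\text{in }\R^d,
\end{equation}
where $dS$ is surface measure on $\partial\Omega$. Next let $X$ be a smooth real vector field. Multiply the equation by $X\cdot\nabla\overline u$ and take real parts. The boundary term containing $p$ vanishes, because $n\cdot\partial_nu=0$. We obtain the Rellich inequality
\begin{equation}\label{eq:Rellich}
 \begin{split}
 \int_{\partial\Omega}(X\cdot n)|\nabla u|^2
 &\lesssim\int_\Omega|\nabla X|\big(|\nabla u|^2+|\lambda||u|^2+|p-c||\nabla u|\big)\\
 &\quad+\int_\Omega|X|\big(|\Ima\lambda||u|+|F|\big)|\nabla u|.
 \end{split}
\end{equation}

For a ball $B$ of radius $t$, define
\[
 [f]_B^2=\frac1t\int_{B\cap\Omega}|f|^2+\int_{B\cap\partial\Omega}|f|^2
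 +\sup_{s>0}\frac1s\int_{B\cap\Omega\cap\{\delta<s\}}|f|^2 .
\]
The next lemma adapts the pressure estimates of \cite{GS2}. We need the decay factor in \eqref{eq:p-local}, and it is here that the $C^1$ boundary is used.

\begin{lem}[Pressure]\label{lem:pressure}
There is a constant $c$ such that
\begin{equation}\label{eq:p-global}
 \int_{\partial\Omega}|p-c|^2+\sup_{s>0}\frac1s\int_{\Omega\cap\{\delta<s\}}|p-c|^2
 \lesssim\int_{\partial\Omega}|\nabla u|^2 .
\end{equation}
For every ball $B$ of radius $t$ that meets $\Omega$,
\begin{equation}\label{eq:p-local}
 t^{1-d}\inf_c\,[p-c]_B^2\lesssim\sum_{m\geq0}2^{-3m/2}(2^mt)^{1-d}\int_{2^mB\cap\partial\Omega}|\nabla u|^2 .
\end{equation}
\end{lem}

\begin{proof}
For a smooth matrix field $g$, let $\cP g$ be the harmonic function with Neumann data $(n_i\partial_k-n_k\partial_i)g_{ik}$ and mean zero on $\partial\Omega$. If $\varphi$ solves a Neumann problem for the Laplacian with $L^2$ data, then
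\begin{equation}\label{eq:dual}
 \int_{\partial\Omega}\cP g\,\partial_n\varphi=-\int_{\partial\Omega}g_{ik}(n_i\partial_k-n_k\partial_i)\varphi .
\end{equation}
By the $L^2$ estimates for the Neumann and Dirichlet problems \cite{Kenig}, the nontangential maximal function of $\cP g$ is bounded in $L^2(\partial\Omega)$ by $C\|g\|_{L^2(\partial\Omega)}$. Hence $\cP$ extends to $L^2(\partial\Omega)$, and \eqref{eq:p-global} holds with $\cP g$ and $g$ in place of $p-c$ and $\nabla u$.

Let $\varphi$ be harmonic near $\overline\Omega$. Testing \eqref{eq:extended} with $\nabla\varphi$ gives $\int_{\partial\Omega}p\,\partial_n\varphi=\int_{\partial\Omega}\partial_nu\cdot\nabla\varphi$. This is the right side of \eqref{eq:dual} for $g_{ik}=\partial_ku_i$. Such functions $\partial_n\varphi$ are dense among the mean-zero functions in $L^2(\partial\Omega)$. Thus $p-\cP g$ is constant for this $g$, and \eqref{eq:p-global} follows.

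Write $g=\sum_{m\geq2}g_m$, where $g_2=g1_{4B}$ and $g_m=g1_{2^mB\setminus2^{m-1}B}$ for $m\geq3$. Put $a_m^2=(2^mt)^{1-d}\int_{\partial\Omega}|g_m|^2$. If $g_m\neq0$, then $\delta\leq2^{m+1}t$ on $2^mB$. Hence
\[
 t^{1-d}[\cP g_2]_B^2\lesssim a_2^2,\qquad
 (2^mt)^{-d}\int_{2^mB\cap\Omega}|\cP g_m|^2\lesssim a_m^2 .
\]
For $m\geq3$, approximation of $g_m$ shows that $\cP g_m$ is locally a weak solution of the homogeneous Neumann problem in $2^{m-1}B\cap\Omega$. Such solutions satisfy scale-invariant H\"older estimates of every order less than one. Indeed, flattening a $C^1$ boundary and reflecting produces coefficients as close to the identity as we wish. Using the order $7/8$, we get $\osc_{B\cap\Omega}\cP g_m\lesssim2^{-7m/8}a_m$. Since $[1]_B^2\lesssim t^{d-1}$, the Cauchy--Schwarz inequality gives \eqref{eq:p-local}.
\end{proof}

The constants in \eqref{eq:Rellich}--\eqref{eq:p-local} do not change when $\Omega$ is dilated.

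\section{The whole space}\label{sec:whole}

\subsection{A virial inequality}

In the next estimate, $v$ and $(\Delta+1)v$ enter only through pointwise products. Thus $(\Delta+1)v$ may be large wherever $v$ is small.

\begin{prop}[Virial inequality]\label{prop:virial}
Let $v\in C_c^\infty(\R^d)$ be real and supported in a ball of radius $L\geq2$. Put $h=(\Delta+1)v$ and
\[
 \cN=\sum_{|\alpha|,|\beta|\leq d+4}\int|\partial^\alpha h|\,|\partial^\beta v| .
\]
Then, with constants depending only on $d$,
\[
 \sup_{y,\ t\geq1}\frac1t\int_{B(y,t)}v^2\lesssim\cN,\qquad
 \|v\|_q^2\lesssim\cN\log L\quad(q_d\leq q\leq\infty).
\]
\end{prop}

\begin{proof}
Set $Q=v^2$, $G=\nabla v\otimes\nabla v$ and $J=\frac12(h\nabla v-v\nabla h)$. Then $\|J,vh\|_1\lesssim\cN$, and
\begin{equation}\label{eq:G}
 \div G=\tfrac14\nabla\Delta Q+J,\qquad \tr G=Q+\tfrac12\Delta Q-vh .
\end{equation}

\emph{The Morrey estimate.} This step uses the multiplier method of Perthame and Vega \cite{PeV}. Let $S=\sup_{y,\,t\geq t_0}t^{-1}\int_{B(y,t)}Q$, where $t_0\geq1$. For $t\geq t_0$, pair the first identity in \eqref{eq:G} with $\nabla\Phi$, where $\Phi=(t^2+|x-y|^2)^{1/2}$. We have $|\nabla\Phi|\leq1$, $\nabla^2\Phi\geq t^2\Phi^{-3}I$ and $|\Delta^2\Phi|\lesssim\Phi^{-3}$. Hence
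\[
 \frac1t\int_{B(y,2t)}|\nabla v|^2\lesssim\int G:\nabla^2\Phi
 =\frac14\int Q\,\Delta^2\Phi-\int J\cdot\nabla\Phi\lesssim t^{-2}S+\cN .
\]
Integrating the second identity against a cutoff now gives $S\lesssim t_0^{-2}S+\cN$. Taking $t_0$ large proves the first assertion.

The same argument applies to $\partial^\alpha v$ for $|\alpha|\leq d+3$. By the Sobolev inequality and a dyadic decomposition,
\begin{equation}\label{eq:sup}
 \|\partial^\alpha v\|_\infty^2\lesssim\cN,\qquad
 \sup_y\int\frac{|\partial^\alpha v(x)|^2}{|x-y|}\,dx\lesssim\cN\log L,\qquad|\alpha|\leq3 .
\end{equation}

\emph{The bilinear estimate.} Let $\Pi$ be a two-dimensional subspace of $\R^d$. Restrict the quadratic form $G(x)$ to $\Pi$ and integrate over the translates of $\Pi^\perp$. The result is a field of nonnegative $2\times2$ matrices on $\Pi$, so the integral of its determinant is nonnegative. By Plancherel's theorem on $\Pi$,
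\[
 0\leq\int_\Pi\Big(\Rea\big(\widehat G_{11}\overline{\widehat G_{22}}\big)-|\widehat G_{12}|^2\Big)\,d\xi .
\]
The integrand does not depend on the orthonormal basis of $\Pi$. At each $\xi$ choose the basis whose first vector is $\omega=\xi/|\xi|$, and drop the last term. Averaging over all $\Pi$ gives
\begin{equation}\label{eq:positive}
 0\leq\Rea\int_{\R^d}|\xi|^{2-d}\,\widehat G_{\omega\omega}\,
 \overline{\big(\tr\widehat G-\widehat G_{\omega\omega}\big)}\,d\xi .
\end{equation}
Put $s=|\xi|^2$, $\mu=-i\xi\cdot\widehat J/s$ and $\gamma=Q-vh=-v\Delta v$. By \eqref{eq:G},
\[
 \widehat G_{\omega\omega}=\mu-\tfrac s4\widehat Q,\qquad
 \tr\widehat G-\widehat G_{\omega\omega}=\widehat\gamma-\tfrac s4\widehat Q-\mu .
\]
Therefore
\[
 \Rea\Big(\widehat G_{\omega\omega}\overline{\big(\tr\widehat G-\widehat G_{\omega\omega}\big)}\Big)
 =\Rea\Big(\mu\overline{\widehat\gamma}+\tfrac s4\widehat Q\,\overline{\widehat{vh}}\Big)
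 -\tfrac1{16}s(4-s)|\widehat Q|^2-|\mu|^2 .
\]
The function $|\xi|^{-d}\xi$ is a constant multiple of the Fourier transform of $x/|x|^2$. Hence the real part on the right contributes to \eqref{eq:positive} at most
\[
 C\iint\frac{|J(y)|\,|\gamma(x)|+|vh(y)|\,|\nabla\Delta Q(x)|}{|x-y|}\,dx\,dy\lesssim\cN^2\log L,
\]
by \eqref{eq:sup}. We conclude that
\begin{equation}\label{eq:bilinear}
 \int(2/|\xi|)^{d-2}\,s(4-s)|\widehat Q|^2\,d\xi\leq C\cN^2\log L .
\end{equation}

\emph{The sign.} The weight in \eqref{eq:bilinear} is negative for $|\xi|>2$. To overcome this, put
\[
 E=2Q+\tfrac12\Delta Q=v^2+|\nabla v|^2+vh,\qquad\widehat E=\tfrac12(4-s)\widehat Q,
\]
and
\[
 X=\int v^2|\nabla v|^2,\quad Y=\int|\nabla v|^4,\quad
 Z=\int|\nabla^2v\,\nabla v|^2,\quad W=\int v\,\nabla v\cdot\nabla^2v\,\nabla v .
\]
Write $\approx$ for equality up to $O(\cN^2)$. By \eqref{eq:sup}, the quartic terms below that contain $h$ or $\nabla h$ are of this size. Integration by parts gives $\int v^4\approx3X$, $Y\approx X-2W$, and
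\[
 Y\approx-\int|\nabla v|^2\nabla v\cdot\Delta\nabla v=\int|\nabla v|^2|\nabla^2v|^2+2Z\geq3Z .
\]
It follows that
\begin{align*}
 \|\nabla E\|_2^2&\approx4(X+2W+Z)\leq\tfrac83(3X-Y)+C\cN^2,\\
 \int s(4-s)|\widehat Q|^2&=4\|\nabla Q\|_2^2-\|\Delta Q\|_2^2\approx16X-4(X+Y)=4(3X-Y).
\end{align*}
Combining these with \eqref{eq:bilinear}, we find
\[
 \tfrac32\|\nabla E\|_2^2+\int\big((2/|\xi|)^{d-2}-1\big)s(4-s)|\widehat Q|^2\leq C\cN^2\log L .
\]
The last integrand is nonnegative. If $d\geq3$, it is at least $c|\xi|^{4-d}|\widehat E|^2$ for $|\xi|\leq1$. Thus, for all $d\geq2$,
\begin{equation}\label{eq:E}
 \int\big(|\xi|^2+|\xi|^{4-d}\big)|\widehat E|^2\,d\xi\lesssim\cN^2\log L .
\end{equation}

\emph{The $L^q$ estimate.} We claim that $\|E\|_{q_d/2}\lesssim\cN\log L$. For $d\geq4$ this is immediate from \eqref{eq:E}. For $d=2,3$ we use Hedberg's argument \cite{Hedberg}. Let $\beta=(4-d)/2$ and $f=(-\Delta)^{\beta/2}E$. The kernel of the multiplier $(1-e^{-|\xi|^2})|\xi|^{-\beta}$ has an integrable radially decreasing majorant. Together with the first step, this gives
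\[
 |E|\leq|E-e^{t^2\Delta}E|+|e^{t^2\Delta}E|\lesssim t^\beta\cM f+t^{1-d}\cN,\qquad t>0 .
\]
Since $q_d=2(d+2)/(d-1)$, optimizing in $t$ yields $|E|\lesssim(\cM f)^{4/q_d}\cN^{1-4/q_d}$. The claim follows from \eqref{eq:E}.

Finally $v^2\leq E+|vh|$, and $vh$ is $O(\cN)$ in both $L^1$ and $L^\infty$. This settles the case $q=q_d$. Larger $q$ follow from \eqref{eq:sup}.
\end{proof}

\subsection{Functions that vanish below a graph}

\begin{lem}[Smallness near a graph]\label{lem:strip}
Let $\psi:\R^{d-1}\to\R$ be continuous, and let $w\in H^2(\R^d)$ vanish on $\{x_d<\psi(x')\}$. For $b>0$ and $0<\eps<1$,
\[
 \|w\|_{L^2(\{x_d<\psi(x')+b\})}\leq C(b,\eps)\,\|(\Delta+1)w\|_2^{1-\eps}\,\|w\|_2^{\eps}.
\]
\end{lem}

\begin{proof}
Write $w=w_0+w_1$, where $\widehat w_0=1_{\{|\xi|\leq2\}}\widehat w$. Then
\[
 \|w_1\|_2\leq a:=\min\{\|w\|_2,\|(\Delta+1)w\|_2\}.
\]
The map $z\mapsto f(z)=w_0(\cdot+ze_d)$ is entire with values in $L^2(\{x_d<\psi\})$, and $\|f(z)\|\leq e^{2|z|}\|w\|_2$. For real $z\leq0$ we have $\|f(z)\|\leq a$, since $w_0=-w_1$ below the graph.

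Consider the slit disc $\{|z|<R\}\setminus(-R,0]$. Choose $R=R(b,\eps)$ so large that the circle has harmonic measure at most $\eps$ at the point $b$. As $\log\|f\|$ is subharmonic, $\|f(b)\|\leq a^{1-\eps}(e^{2R}\|w\|_2)^\eps$. This bounds $w_0$ on $\{x_d<\psi+b\}$, and the lemma follows.
\end{proof}

\section{A bounded \texorpdfstring{$C^1$}{C1} domain}\label{sec:bounded}

Consider a single problem \eqref{eq:S} with $r=|\lambda|^{1/2}\geq1$. The functions $r^2u(x/r)$, $rp(x/r)$ and $F(x/r)$ solve the same problem in $D=r\Omega$, with a parameter of modulus one. In the next two subsections we work in $D$. Thus we assume $|\lambda|=1$, $\lambda\neq-1$ and $F\in C^\infty_{c,\sigma}(D)$. The symbols $\delta$ and $[\,\cdot\,]_B$ refer to $D$, and all constants are independent of $r$. With $T=\pi/(\pi-|\arg\lambda|)\geq1$ we have
\begin{equation}\label{eq:T}
 |1+\lambda|\lesssim1/T,\qquad|a+\lambda b|\gtrsim(a+b)/T\quad(a,b\geq0).
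\end{equation}

\subsection{Localized energy and boundary stress}

For a ball $B=B(x_0,L)$, put
\[
 \cA_B^2=\frac{T^2}L\int\Big(1+\frac{|x-x_0|}L\Big)^{-d-1/4}|F|^2\,dx .
\]

\begin{prop}[The local $L^2$ estimate]\label{prop:L2}
There is $K=K(\Omega)\geq1$ such that every ball $B$ of radius $L=\min\{KT,r\}$ that meets $D$ satisfies
\[
 \frac1L\int_B\big(|u|^2+|\nabla u|^2\big)+\int_{B\cap\partial D}|\nabla u|^2+\inf_c\,[p-c]_B^2+L\int_B|F|^2\lesssim\cA_B^2 .
\]
\end{prop}

\begin{proof}
The bound for the last term is clear. Fix a smooth field $X_0$ with $X_0\cdot n\geq1$ on $\partial D$, $|X_0|\lesssim1$ and $|\nabla X_0|\lesssim1/r$. The energy identity and \eqref{eq:T} give $\|u,\nabla u\|_2\lesssim T\|F\|_2$. By \eqref{eq:p-global}, $\int_D|p-c|^2\lesssim r\int_{\partial D}|\nabla u|^2$. Hence \eqref{eq:Rellich} with $X=X_0$ yields
\begin{equation}\label{eq:global-flux}
 \int_{\partial D}|\nabla u|^2\lesssim(T^{-1}+r^{-1})\,T^2\|F\|_2^2 .
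\end{equation}
If $r\leq KT$, then $L=r$ and the weight in $\cA_B$ is bounded below on $D$. In this case the global estimates and \eqref{eq:p-global} prove the proposition.

Now let $L=KT\leq r$. Put $L_m=2^mL$, $K_m=2^mK$, $B_m=2^mB$, and
\begin{align*}
 U_m&=L_m^{-d}\int_{B_m}\big(|u|^2+|\nabla u|^2\big),&
 \Gamma_m&=L_m^{1-d}\int_{B_m\cap\partial D}|\nabla u|^2,\\
 \Phi_m&=T^2L_m^{-d}\int_{B_m}|F|^2,&
 \Pi_m&=L_m^{1-d}\inf_c\,[p-c]^2_{B_m}.
\end{align*}
We claim that, with constants independent of $K$,
\begin{align}
 U_m&\lesssim\Phi_{m+1}+K_m^{-2}(U_{m+1}+\Pi_{m+1}),\label{eq:it1}\\
 \Gamma_m&\lesssim K_m(U_{m+1}+\Phi_{m+1})+K_m^{-1}\Pi_{m+1},\label{eq:it2}\\
 \Pi_m&\lesssim\sum_{i\geq0}2^{-3i/2}\Gamma_{m+i}.\label{eq:it3}
\end{align}
Let $\zeta\geq0$ be a standard cutoff for $B_m\subset B_{m+1}$. Testing the equation with $\zeta^2\overline u$ and using \eqref{eq:T}, we get
\[
 T^{-1}\|\zeta u,\zeta\nabla u\|_2^2\lesssim\|\zeta u\|_2\,
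 \big\|F,\,L_m^{-1}\nabla u,\,L_m^{-1}(p-c)\big\|_{L^2(B_{m+1}\cap D)} .
\]
This is \eqref{eq:it1}. If $L_m\leq(2+\diam\Omega)r$, apply \eqref{eq:Rellich} with $X=\zeta X_0$, for which $|\nabla X|\lesssim1/L_m$. It gives
\[
 \Gamma_m\lesssim K_m(U_{m+1}+\Phi_{m+1})+(\Pi_{m+1}U_{m+1})^{1/2},
\]
and \eqref{eq:it2} follows. For larger $m$ we have $D\subset B_m$, and \eqref{eq:it2} follows from \eqref{eq:global-flux}. Estimate \eqref{eq:it3} is \eqref{eq:p-local}.

Let $\mathbf U,\mathbf\Phi,\mathbf\Gamma,\mathbf\Pi$ be the sums over $m\geq0$, with weights $2^{-m/4}$, of $U_m$, $\Phi_m$, $K_m^{-1}\Gamma_m$ and $K_m^{-1}\Pi_m$. All four sums are finite. Since $5/4<3/2$, the three inequalities give
\[
 \mathbf U\lesssim\mathbf\Phi+K^{-2}\mathbf U+K^{-1}\mathbf\Pi,\qquad
 \mathbf\Pi\lesssim\mathbf\Gamma\lesssim\mathbf U+\mathbf\Phi+K^{-1}\mathbf\Pi .
\]
For large $K$ we obtain $\mathbf U+\mathbf\Gamma+\mathbf\Pi\lesssim\mathbf\Phi\lesssim L^{1-d}\cA_B^2$. The terms with $m=0$ give the proposition.
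\end{proof}

\subsection{The local \texorpdfstring{$L^q$}{Lq} estimate}

Here $u^\sharp(x)$ denotes the mean of $|u|$ over $B(x,1)$.

\begin{prop}[Gain of integrability]\label{prop:Lq}
Let $B$ be any ball of radius $L=\min\{KT,r\}$. For $q\geq q_d$ and $\eps>0$,
\[
 \|u^\sharp\|_{L^q(B)}+\|u\|_{L^2(B\cap\{\delta<10\})}
 +\sup_{y,\ t\geq1}t^{-1/2}\|u\|_{L^2(B\cap B(y,t))}\lesssim L^\eps\cA_B .
\]
\end{prop}

\begin{proof}
Moving the center of $B$ by $O(L)$ changes $\cA_B$ by a bounded factor. For bounded $L$, the claim therefore follows from Proposition \ref{prop:L2}. Let $L$ be large. By a partition of unity, it suffices to bound the three norms of $\zeta u$ over $\R^d$. Here $B$ meets $D$, $\zeta\in C_c^\infty(c_0B)$ and $|\nabla^i\zeta|\lesssim L^{-i}$. Since $L\leq r$, we can fix $c_0=c_0(\Omega)<1/10$ so that either $3c_0B$ misses $\partial D$, or, after a rotation, $D$ agrees in $3c_0B$ with the region above the graph of a $1$-Lipschitz function $\psi$. Write $\cA=\cA_B$, and choose $c$ with $[p-c]_B\lesssim\cA$.

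\emph{The Helmholtz equation.} By \eqref{eq:extended},
\[
 (\Delta+1)(\zeta u)=\zeta\nabla\widetilde p-\zeta\tau\,dS+h_0,\qquad
 h_0=(1+\lambda)\zeta u-\zeta F+[\Delta,\zeta]u .
\]
Proposition \ref{prop:L2} and \eqref{eq:T} give $\|h_0\|_2\lesssim L^{-1/2}\cA$. The trace inequality gives $\|\zeta\tau\,dS\|_{H^{-1}}\lesssim\cA$. Since $p$ is harmonic,
\begin{equation}\label{eq:gradp}
 \int_{\frac12B\cap\{\delta>1\}}|\nabla\widetilde p|^2
 \lesssim\int_{B\cap\{\delta>1/2\}}(\delta^{-2}+L^{-2})|\widetilde p|^2\lesssim\cA^2 .
\end{equation}
Also $\int_{B\cap\{\delta<3\}}|\widetilde p|^2\lesssim\cA^2$. Hence $\|\zeta\nabla\widetilde p\|_{H^{-1}}\lesssim\cA$, and so
\[
 \|(\Delta+1)(\zeta u)\|_{H^{-1}}\lesssim\cA .
\]

\emph{Smoothing.} Choose a radial $\vartheta\in C_c^\infty(B(0,1))$ whose convolution symbol $m(\xi)$ equals $1$ on the unit sphere. Put
\[
 v=-\Delta\vartheta*(\zeta u),\qquad h=(\Delta+1)v .
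\]
The quotient $(1-|\xi|^2m(\xi))/(1-|\xi|^2)$ is $O((1+|\xi|)^{-2})$. Thus, for every fixed $i$,
\begin{equation}\label{eq:vh}
 \|\zeta u-v\|_2\lesssim\cA,\qquad\|h\|_{H^i}\lesssim\cA,\qquad\|v\|_{H^i}\lesssim L^{1/2}\cA .
\end{equation}
On $\{\delta>2\}$ the term $\tau\,dS$ does not contribute to $h$. As $\widetilde p$ is harmonic off $\partial D$, we have $h=-\Delta\vartheta*h_0-\vartheta*([\Delta,\zeta]\nabla\widetilde p)$ there. Moving derivatives onto $\vartheta$ and using \eqref{eq:gradp}, we get
\[
 \|h\|_{H^i(\{\delta>2\})}\lesssim L^{-1/2}\cA .
\]
If $\supp v$ meets $\{\delta<10\}$, then $v$ vanishes on $\{x_d<\psi-2\}$. Moreover, $x_d<\psi+20$ on $\supp v\cap\{\delta<10\}$. Lemma \ref{lem:strip}, applied to the derivatives of $v$, and \eqref{eq:vh} give
\begin{equation}\label{eq:v-strip}
 \|v\|_{H^i(\{\delta<10\})}\lesssim L^\eps\cA .
\end{equation}

\emph{Conclusion.} Apply Proposition \ref{prop:virial} to the real and imaginary parts of each component of $v$. With $i=d+4$,
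\[
 \cN\lesssim\|h\|_{H^i}\|v\|_{H^i(\{\delta<10\})}+\|h\|_{H^i(\{\delta>2\})}\|v\|_{H^i}\lesssim L^\eps\cA^2 .
\]
Together with \eqref{eq:v-strip}, this bounds the three norms of $v$. The three norms of $\zeta u-v$ are at most a multiple of its $L^2$ norm, which is $O(\cA)$.
\end{proof}

We record a consequence for Section \ref{sec:lower}. If $r\geq KT$, then for every $F\in L^2(D;\C^d)$,
\begin{equation}\label{eq:apriori}
 \|u\|_{L^2(\{\delta<10\})}+\sup_{y,\ t\geq1}t^{-1/2}\|u\|_{L^2(B(y,t))}\lesssim T^{1/2+\eps}\|F\|_2 .
\end{equation}
Indeed, by projection and density we may take $F\in C^\infty_{c,\sigma}(D)$. For a cover by balls of radius $L$ with bounded overlap, $\sum_B\cA_B^2\lesssim T\|F\|_2^2$. Now sum the squares of the local estimates.

\subsection{Independent parameters}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
We return to $\Omega$. The case $q=2$ follows from the spectral theorem and Lemma \ref{lem:reduce}.

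\emph{The case $q>2$.} We may assume $F_j\in C^\infty_{c,\sigma}(\Omega)$. Fix $a>q$, and put $\Theta=\theta^{-1-\sigma(a)-\eps}$ and $k_t(x)=t^{-d}(1+|x|/t)^{-d-1/4}$. We claim that for each $j$ there is $t_j>0$ such that every ball $B$ of radius $t_j$ satisfies
\begin{equation}\label{eq:local}
 \Big(\frac1{|B|}\int_B|\rho_j^2u_j^\sharp|^a\Big)^{2/a}\lesssim\Theta^2\inf_B\,\big(k_{t_j}*|F_j|^2\big).
\end{equation}
If $|\lambda_j|<1$, take $t_j=1$ and use $\|u_j^\sharp\|_\infty\lesssim\|u_j\|_2\lesssim\theta^{-1}\|F_j\|_2$.

If $|\lambda_j|\geq1$, rescale and take $t_j=L/r$. In the rescaled variables,
\[
 \cA_B\simeq TL^{(d-1)/2}\inf_B\,(k_L*|F|^2)^{1/2}.
\]
For $a\geq q_d$, Proposition \ref{prop:Lq} gives \eqref{eq:local} with $TL^{(d-1)/2-d/a+\eps}=TL^{\sigma(a)+\eps}$ in place of $\Theta$. For the exponent $2$, Proposition \ref{prop:L2} gives the factor $T$. On $[2,q_d]$ the function $\sigma(a)$ is affine in $1/a$, with $\sigma(2)=0$. So H\"older's inequality gives the factor $TL^{\sigma(a)+\eps}$ in this range too. Since $L\lesssim T\lesssim1/\theta$, the claim follows.

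Let $0\leq\omega\in L^{(q/2)'}(\R^d)$ and $s=(a/2)'<(q/2)'$. Put $\omega_1=(\cM\omega^s)^{1/s}$. Cover $\R^d$ by balls of radius $t_j$ with bounded overlap. H\"older's inequality and \eqref{eq:local} give
\[
 \int|\rho_j^2u_j^\sharp|^2\omega\lesssim\Theta^2\int(k_{t_j}*|F_j|^2)\,\omega_1\lesssim\Theta^2\int|F_j|^2\,\cM\omega_1 .
\]
The last weight is independent of $j$, and $\|\cM\omega_1\|_{(q/2)'}\lesssim\|\omega\|_{(q/2)'}$. Summing over $j$ and taking the supremum over $\omega$, we find $\|\rho^2u^\sharp\|_q\lesssim\Theta\|F\|_q$. Apply Lemma \ref{lem:reduce}, and take $a$ close to $q$.

\emph{The case $q<2$.} The bound for $\rho^2u$ follows by duality, because $\sigma(q)=\sigma(q')$. The first inequality of Lemma \ref{lem:reduce} then bounds $\rho\nabla u$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

In this section $T$ is a large parameter, $k=e^{i/T}$ and $\lambda=-k^2$. Then $\lambda\in\Sigma_\theta$ for $\theta\leq1/T$, and $T$ is comparable to the number called $T$ in Section \ref{sec:bounded}. We write $n=d-1$ and $\nabla^\perp=(\partial_d,0,\dots,0,-\partial_1)$.

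\subsection{A wave above a graph with small slope}

\begin{lem}[Groove and mirror]\label{lem:groove}
Let $\eta,\beta>0$ be small, depending on $d$. Put $M=T^\beta$ and $H=MT^{1/3}$. For all large $T$ there are $\psi\in C_c^\infty(\R^{d-1})$ with $\|\nabla\psi\|_\infty\leq C_d\eta$, a field $u\in C^\infty_{c,\sigma}(\{x_d>\psi\})$, a set $\mathcal E$, and a finite decomposition
\[
 (\lambda-\Delta)u=G+f_0+\sum_{i\geq1}f_i
\]
with the following properties. The implicit constants depend only on $d,\eta,\beta$.
\begin{enumerate}[\upshape(i)]
\item $\|G\|_a\lesssim T^{-1/2}(TH^n)^{1/a-1/2}$ for $1\leq a\leq2$.
\item $f_0$ is supported at distance less than $10$ from the graph, each other $f_i$ is supported in a ball of radius $t_i\geq1$, and
\[
 \|f_0\|_2+\sum_{i\geq1}t_i^{1/2}\|f_i\|_2\lesssim M^{-1/2}.
\]
\item $\int_{\mathcal E}|u|^2\simeq T$, and $|u|\lesssim M^{3n/2}T^{-n/2}$ on $\mathcal E$.
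\end{enumerate}
\end{lem}

\begin{proof}
Write $x=(x_1,y)$ and $y=(y',x_d)$; the variable $y'$ is absent if $d=2$. Fix a smooth $\chi$ on $\R$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Let $\chi_0$ denote a smooth cutoff that equals $1$ for $|z|\leq1/2$ and is supported in $|z|<1$. Exponents $C$ depend only on $d$, and $\beta$ is so small that $M^C\leq H^{1/2}$ and $H^2\leq T$.

\emph{The groove.} The Dirichlet operator $-\Delta+2z_n$ on $\{z\in\R^n:z_n>\eta(1+|z'|^2)^{1/2}\}$ has a confining potential. Let $\phi$ be its normalized ground state, with eigenvalue $E_0$. It is smooth up to the boundary, and all its derivatives decay exponentially.

With $R=H^3$, introduce coordinates $s,t$ by
\[
 x_1=(R-t)\sin(s/R),\qquad x_d=R-(R-t)\cos(s/R).
\]
Put $z=(y',t)/H$ and $g(y')=\eta(H^2+|y'|^2)^{1/2}$. The wall of the groove is $\{t=g(y')\}$. Let $\nu$ be the square root of $k^2-E_0H^{-2}$ near $1$, and set
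\[
 w_0=H^{-n/2}e^{i\nu s}\phi(z)\chi_0(z/M),\qquad-2T\leq s\leq0,\quad t>g(y').
\]
In these coordinates
\[
 \Delta=(1-t/R)^{-2}\partial_s^2+\partial_t^2-(R-t)^{-1}\partial_t+\Delta_{y'},\qquad t/R=z_nH^{-2}.
\]
The terms of order $H^{-2}$ in $(\Delta+k^2)w_0$ cancel. Hence this function and its gradient are $O(H^{-4-n/2}(1+|z|)^{-d})$.

\emph{The beam and the mirror.} Put
\[
 \widetilde\phi(z)=\phi(z)\chi_0(z/M)\,\chi\big(M(z_n-\eta(1+|z'|^2)^{1/2})\big).
\]
Then $\|\phi-\widetilde\phi\|_2\lesssim M^{-1}$. Let $A_1=H^{-n/2}\widetilde\phi(y/H)$ and $w_1=e^{ikx_1}A_1$. This beam is supported where $|y|\leq MH$ and $x_d\geq g(y')+H/M$.

Let $x_*=-M^2He_d$, and put
\[
 \varrho=|x-x_*|,\qquad\omega=(x-x_*)/\varrho,\qquad m=\varrho-x_1-MH .
\]
The mirror is the part of the paraboloid $\{m=0\}$ where $|y|\leq2MH$. It lies on the graph of the concave function $-M^2H+(2MHx_1+M^2H^2-|y'|^2)^{1/2}$. On the mirror this function has gradient $O(1/M)$, and $x_1=\frac12M^3H(1+O(1/M))$.

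Define the reflected wave
\[
 w_2=-e^{ik(\varrho-MH)}A_2,\qquad A_2=\varrho^{-n/2}b(\omega),
\]
by requiring $A_2=A_1$ on $\{m=0\}$. On this paraboloid, $y\mapsto\omega$ is an inverse stereographic projection with conformal factor $1/\varrho$. Therefore $\|b\|_{L^2(S^n)}=\|\widetilde\phi\|_2\simeq1$ and $|b|\lesssim M^{3n/2}$. The derivatives of $b$ up to order three are $O(M^C)$. In polar coordinates we see that $(\Delta+k^2)w_2$ and its gradient are $O(M^C\varrho^{-2-n/2})$ for $\varrho\geq1$.

\emph{The field.} Let $\ell=M^3H$ and $\zeta=\chi(3+x_1/\ell)$. Set $u=\nabla^\perp w$, where
\[
 w=(1-\zeta)\,\chi(3+s/T)\,\chi(t-g(y'))\,w_0+\zeta\,\chi(Mm)\,\chi_0\Big(\frac x{MT}\Big)(w_1+w_2).
\]
On $\mathcal E=\{x_1>0,\ T<\varrho<2T\}$ we have $w=w_2$. Since $\omega_1\simeq1$ on $\supp b$, this gives (iii).

\emph{The graph.} For $|x'|\leq8MT$ put
\[
 \psi_1=R-\big((R-g(y'))^2-\min\{x_1,0\}^2\big)^{1/2}.
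\]
Its graph is the wall of the groove for $x_1\leq0$, and $\psi_1=g$ for $x_1\geq0$. Let $\psi_2$ be the infimum of the affine functions tangent to the mirror. Both functions have slope at most $2\eta$, and $\psi_2<0<\psi_1$ for $x_1\leq0$. The graph of $\max\{\psi_1,\psi_2\}$ therefore contains the wall of the groove and the part of the mirror met by the beam.

The second term of $w$ is supported on rays that arrive at the mirror parallel to $e_1$, and on their reflections. These rays stay at least $H/(2M)$ above the graph of $\psi_1$. They also lie above the tangent plane at their point of reflection. At distance $l\leq\ell/4$ from that point, the height above the plane and $Mm$ are both comparable to $l/M$. Hence $\supp w$ lies at a positive distance above both graphs, and the layer $\{1\leq Mm\leq2\}$ meets it within distance $2$ of the mirror.

To obtain $\psi$, mollify $\max\{\psi_1,\psi_2\}$ at a small scale and cut it off between $|x'|=4MT$ and $|x'|=7MT$.

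\emph{The errors.} We have $(\lambda-\Delta)u=-\nabla^\perp(\Delta+k^2)w$. Let $G$ consist of the terms in which $\chi(3+s/T)$ is differentiated. Then $|G|\lesssim T^{-1}H^{-n/2}(1+|z|)^{-d}$ and $-2T\leq s\leq-T$ on its support. This gives (i). The remaining terms contribute to (ii) as follows.
\begin{enumerate}[\upshape(1)]
\item The terms containing $(\Delta+k^2)w_0$ have norm $O(T^{1/2}H^{-4})$ and lie in a ball of radius $O(T)$. They contribute $O(TH^{-4})=O(1/H)$.
\item Where $1\leq t-g\leq2$, the function $w_0$ and its derivatives are $O(H^{-1-n/2}(1+|z|)^{-d})$, because $\phi$ vanishes on the boundary. The terms with derivatives of $\chi(t-g)$ thus have norm $O((TH^{-3})^{1/2})=O(M^{-3/2})$. We put them in $f_0$.
\item On $\supp\nabla\zeta\cap\{|y|\leq2MH\}$, the quantities $s-x_1$, $t-x_d$ and $(\nu-k)s$ are $O(M^C/H)$, and so are their derivatives. Hence $\chi(t-g)w_0-w_1$ has $H^2$ norm $O(\ell^{1/2}/M)$ on this set, which has diameter $O(\ell)$. The terms with derivatives of $\zeta$ contribute $O(1/M)$.
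\item The terms containing $(\Delta+k^2)w_1$ contribute $O(\ell M^CH^{-2})$. Those containing $(\Delta+k^2)w_2$ contribute $O(M^C2^{-i})$ on each shell $\varrho\simeq2^i\gtrsim\ell$. The total is $O(M^C/H)$.
\item We have $w_1+w_2=e^{ikx_1}(A_1-e^{ikm}A_2)$. In the layer $1\leq Mm\leq2$, the function $m$ and its first two derivatives are $O(1/M)$. Also $A_1-A_2$ and the first two derivatives of $A_1,A_2$ are $O(M^CH^{-1-n/2})$ there. So $w_1+w_2$ and its first two derivatives are $O(M^{-1}|A_1|+M^CH^{-1-n/2})$. The relevant part of the layer lies in $|y|\leq2MH$, and meets each line parallel to $e_1$ in length $O(M)$. The terms with derivatives of $\chi(Mm)$ therefore have norm $O(M^{-1/2})$. We put them in $f_0$.
\item Since $\Ima k\simeq1/T$, the terms with derivatives of $\chi_0(x/MT)$ contribute $O(T^Ce^{-cM})$.
\end{enumerate}
This proves (ii).
\end{proof}

\subsection{Optimality of the exponents}

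\begin{proof}[Proof of Theorem \ref{thm:lower}]
We bound from below the norm of $F\mapsto u$ on $L^q(r\Omega)$, for the parameter $\lambda=-k^2$ and suitable $r$. By scaling, this norm is at most $C_q(\theta,\Omega)$ when $\theta\leq1/T$. By duality we may assume $q\geq2$. It suffices to treat $T=2^i$ for large $i$.

\emph{Part} (a). Take $r$ so large that, after a translation, $B(0,T)\subset r\Omega$. Put
\[
 u=\nabla^\perp\Big(\chi_0(x/T)\int_{S^{d-1}}e^{ikx\cdot\xi}\,dS(\xi)\Big),\qquad F=(\lambda-\Delta)u .
\]
Then $\|u\|_q\gtrsim1$, and $F$ is supported in $T/2\leq|x|\leq T$. The asymptotics of Bessel functions give $|F|\lesssim T^{-(d+1)/2}$. Hence $\|F\|_q\lesssim T^{-1/2-d\kappa}$, which proves (a).

\emph{Part} (b). For each large integer $h$ and all $i\geq i(h)$, apply Lemma \ref{lem:groove} with $\beta=1/h$, $T=2^i$ and $\eta=\eta_{h,i}\leq1/h$. Let $\eta_{h,i}\to0$ as $i\to\infty$, so slowly that the lemma applies with all its implicit constants at most $\log T$.

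Start from a smooth bounded domain with a flat piece of boundary. Insert in this piece a translate of each of the graphs, contracted by a factor $1/r_{h,i}$ with $r_{h,i}\geq T^2$. Choose these factors so that each bump, together with the support of its field, lies well inside its own small ball. We take the balls disjoint and shrinking to a point. Only finitely many slopes exceed any given positive number. The resulting domain $\Omega_*$ is therefore $C^1$.

Fix $h$, and let $i\to\infty$. Work in the translate of $r_{h,i}\Omega_*$ that contains the field $u$ of Lemma \ref{lem:groove}. Let $U$ be the Stokes velocity with parameter $\lambda$ and force $F=\overline u\,1_{\mathcal E}$. Testing its equation with $u$ gives
\[
 \int_{\mathcal E}|u|^2=\int G\cdot U+\sum_{l\geq0}\int f_l\cdot U .
\]
In the rest of the proof, $\lesssim$ allows powers of $\log T$. By (ii), (iii) and \eqref{eq:apriori} with $\eps=\beta/4$, the last sum is $\lesssim M^{-1/2}T^{1+\beta/4}=T^{1-\beta/4}$. Hence $T\lesssim\|G\|_{q'}\|U\|_q$. By (i) and (iii),
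\[
 \|G\|_{q'}\lesssim T^{-1/2+\kappa}H^{n\kappa},\qquad
 \|F\|_q\leq\|F\|_2^{2/q}\|F\|_\infty^{2\kappa}\lesssim M^{3n\kappa}T^{1/2-d\kappa}.
\]
It follows that
\[
 \|U\|_q\gtrsim T^{1+\frac23n\kappa-4n\kappa\beta}\,\|F\|_q .
\]
Since $\beta=1/h$ can be taken arbitrarily small, this proves (b).
\end{proof}

\end{document}
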